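\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cA}{\mathcal A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fW}{\mathfrak W}
\newcommand{\bo}{\bar\omega}

\title{\scshape Quantum Unique Ergodicity for the Self-Dual Kicked Ising Chain}
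\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strong eigenstate thermalization hypothesis for a chain of qubits with nearest-neighbor interactions. The model is the kicked Ising chain at its self-dual point, with longitudinal fields that satisfy a non-resonance condition. Independent continuously distributed fields of any strength qualify, as do explicit quasi-periodic fields. We show that, as the chain grows, \emph{every} Floquet eigenstate is asymptotically maximally mixed on all but a vanishing fraction of the blocks of any fixed length. More generally, every initial state is locally close to infinite temperature at most times, on a time scale that depends neither on the state nor on the length of the chain. The proof classifies the invariant states of the infinite chain, using a Kramers--Wannier duality between neighboring light rays.
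\end{abstract}

\section{Introduction}

Quantum Unique Ergodicity (QUE) is the prediction that a chaotic quantum system has no exceptional eigenstates: all of them equidistribute \cite{RS,No}. Its many-body form is the strong Eigenstate Thermalization Hypothesis (ETH), which says that each eigenstate of a chaotic system is locally indistinguishable from thermal equilibrium \cite{De,Sr,DKPR}. A periodically driven system has no conserved energy, so its eigenstates are expected to look locally like the state of infinite temperature \cite{DR,LDM}.

The prediction is well understood for Wigner matrices. Let $\psi_1,\dots,\psi_N$ be the eigenvectors of an $N\times N$ Wigner matrix, let $A$ be deterministic with $\|A\|\le1$, and write $\tr$ for the normalized trace. Then, with high probability \cite{CES},
\begin{equation}\label{e:wigner}
\max_{i,j}\big|\langle\psi_i,A\psi_j\rangle-\delta_{ij}\tr A\big|\le N^{-1/2+\varepsilon}.
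\end{equation}
The fluctuations of the diagonal terms are Gaussian in the bulk \cite{CES2} and, as shown by Benigni, Chen, Lopatto and Xie, at the spectral edge \cite{BCLX}.

Wigner matrices are studied here as substitutes for systems with local interactions. The substitution is drastic. A chain of $L$ qubits has dimension $N=2^L$ and is specified by $O(L)$ parameters, while the proofs of \eqref{e:wigner} use about $4^L$ independent entries. For local systems there are general results on \emph{most} eigenstates, but these also hold for integrable chains and do not imply thermalization. The real question concerns the remaining eigenstates. It depends on the model, since some non-integrable chains do have non-thermal eigenstates, known as many-body scars \cite{SM,TMASP}.

In this article we rule out exceptional eigenstates for the self-dual kicked Ising chain, a standard minimal model of many-body quantum chaos \cite{AWGG,BKP1}. The local dimension is two, the interactions have range one and fixed strength, and no randomness is needed. We know of no earlier proof of strong ETH for a model of this kind.

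\subsection{Main Results}

We begin with the model. Let $X_x,Y_x,Z_x$ be the Pauli matrices at the site $x$ of the ring $\Z/L\Z$.

\begin{definition}[Self-dual kicked Ising chain]
Given real fields $h=(h_x)_{x\in\Z/L\Z}$, the Floquet operator on $(\mathbb C^2)^{\otimes L}$ is
\begin{equation}\label{e:U}
U_h=\exp\Big(-\frac{\ii\pi}{4}\sum_x X_x\Big)\exp\Big(-\frac{\ii\pi}{4}\sum_x Z_xZ_{x+1}-\ii\sum_x h_xZ_x\Big).
\end{equation}
\end{definition}

\begin{definition}[Non-resonance]\label{d:nr}
A family of fields $h=h^{(L)}$, one for each $L$, is \emph{non-resonant} if for every $k\ge1$ and every nonzero $m\in\{-1,0,1\}^k$,
\begin{equation}\label{e:nr}
\lim_{\eta\downarrow0}\ \limsup_{L\to\infty}\ \frac1L\,\#\Big\{x:\ \operatorname{dist}\Big(\sum_{j=1}^k m_jh_{x+j},\ \frac\pi2\Z\Big)<\eta\Big\}=0.
\end{equation}
\end{definition}

\begin{remark}\label{r:examples}
The following fields, restricted to $1\le x\le L$, are non-resonant (see Appendix~\ref{a:examples}).
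\begin{enumerate}
\item Almost every i.i.d.\ sequence whose common law has no atoms. The disorder may be arbitrarily weak or arbitrarily strong.
\item The sequence $h_x=\lambda\cos(2\pi\beta x+\vartheta)$, for any $\lambda\neq0$, any $\vartheta$, and any irrational algebraic $\beta$, such as the golden ratio.
\end{enumerate}
\end{remark}

For a density matrix $\rho$ on the ring, let $\rho_{x,\ell}$ be its reduced density matrix on the sites $x+1,\dots,x+\ell$. We measure the distance from equilibrium by
\[
d_\ell(\rho)=\frac1L\sum_x\big\|\rho_{x,\ell}-2^{-\ell}I\big\|_1,
\]
where $\|\cdot\|_1$ is the trace norm. For a unit vector $\psi$, put $d_\ell(\psi)=d_\ell(\psi\psi^*)$. Our main result is the following.

\begin{theorem}[Strong ETH]\label{t:eth}
Let the fields be non-resonant. Then for every $\ell\ge1$,
\[
\lim_{L\to\infty}\ \sup_\psi\ d_\ell(\psi)=0,
\]
where the supremum is over all unit eigenvectors $\psi$ of $U_h$.
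\end{theorem}

No assumption is made on the multiplicities of the eigenvalues. The theorem gives a counterpart of \eqref{e:wigner} for macroscopic observables.

\begin{corollary}\label{c:macro}
Let the fields be non-resonant. Fix an operator $A$ on finitely many sites, let $A_x$ be its translate by $x$, and set $\bar A=L^{-1}\sum_xA_x$. Then $\sup_\psi\|\bar A\psi-(\tr A)\psi\|\to0$. In particular, for any orthonormal eigenbases $(\psi_i)$ of $U_h$,
\[
\lim_{L\to\infty}\ \max_{i,j}\big|\langle\psi_i,\bar A\psi_j\rangle-\delta_{ij}\tr A\big|=0.
\]
\end{corollary}

Theorem~\ref{t:eth} is a special case of a dynamical statement, which also tolerates small local perturbations. Call $V$ \emph{$\delta$-small} if $V=\sum_xv_x$, where $v_x$ is self-adjoint, acts on the sites $x$ and $x+1$, and has $\|v_x\|\le\delta$.

\begin{theorem}[Thermalization of every state]\label{t:dyn}
Let the fields be non-resonant, and fix $\ell\ge1$ and $\varepsilon>0$. There exist $\delta>0$ and $L_0,T_0$ with the following property. Let $L\ge L_0$ and $T\ge T_0$, let $V,V'$ be $\delta$-small, and put $U=e^{-\ii V}U_he^{-\ii V'}$. Then every density matrix $\rho$ satisfies
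\begin{equation}\label{e:dyn}
\frac1T\sum_{t=0}^{T-1}d_\ell\big(U^t\rho\,U^{-t}\big)\le\varepsilon .
\end{equation}
In particular, $d_\ell(\psi)\le\varepsilon$ for every unit eigenvector $\psi$ of $U$.
\end{theorem}

Both averages in \eqref{e:dyn} stand outside the norm. Persistent oscillations and spatial patterns of positive density are therefore excluded as well.

\begin{remark}\label{r:sharp}
Neither average can be replaced by a maximum. For the time average, take $\rho$ to be the backward evolution of a product state. For the spatial average, Appendix~\ref{a:examples} gives non-resonant fields and an eigenstate in which two neighboring spins are in a pure state. Some condition on the fields is also needed, since Theorem~\ref{t:eth} fails for $h\equiv0$.

Our proof uses compactness and gives no rate, so it says nothing about the fluctuations. It does not cover constant fields, and away from the self-dual point it gives only the approximate statement in Theorem~\ref{t:dyn}.
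\end{remark}

\subsection{Related Works}

For Wigner matrices, QUE was first proved in \cite{BY}, and the optimal bound \eqref{e:wigner} in \cite{CES}. Recent results include quantitative eigenvector universality \cite{BL}, Gumbel laws for the largest entries \cite{BBS,Os}, and ETH at singularities of the density of states \cite{EHR} and for general deformations \cite{CEH}. Translation-invariant spin systems were treated in \cite{SHRE}, with random interactions that involve all the spins. These works give much finer information than Theorem~\ref{t:eth}, but they concern mean-field models with a number of random parameters that is polynomial in the dimension.

For local Hamiltonians, thermality of most eigenstates is called weak ETH; see \cite{BKL,KLW,Mo}. In translation-invariant chains the exceptional fraction is exponentially small \cite{Mo}, which still leaves room for exponentially many exceptions. Numerical evidence that there are none in chaotic Ising chains, both static and kicked, is given in \cite{KIH}.

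The space-time duality of \eqref{e:U} was found in \cite{AWGG}. Bertini, Kos and Prosen used it to compute the disorder-averaged spectral form factor at fixed time \cite{BKP1}, and to prove thermalization for special product states \cite{BKP2}. The model belongs to the class of dual-unitary circuits \cite{BKP3}, for which a family of solvable initial states \cite{PBCP} and the statistics of matrix elements \cite{FP} have been studied. These results concern averages over the spectrum or particular initial states. Dual unitarity alone cannot control every eigenstate, because some dual-unitary circuits have scars \cite{LDPG}.

\subsection{Proof Strategy}

We never analyze a finite-volume eigenvector directly. As in the proof of arithmetic QUE \cite{Li}, we pass to a limit and classify the invariant objects that can arise. There are three steps.

\begin{enumerate}
\item Viewing an evolving state from a uniformly random point of space-time gives, in the limit, a random state of the infinite chain whose law is invariant under space and time translations. We must show that this state is almost surely the trace.
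\item We show that it is tracial on the observables attached to a single light ray.
\item Using both families of light rays, we extend this to all observables.
\end{enumerate}

The second step is the heart of the proof. The Heisenberg operators $Z_x(t)$ on a light ray commute. Together with products of pairs on an adjacent ray, they generate an auxiliary spin chain, on which translation along the ray acts as the shift. This chain has two spin-flip automorphisms $F^+$ and $F^-$, one for each adjacent ray. The $F^+$-even observables of one ray are exactly the $F^-$-even observables of the next, which is a Kramers--Wannier duality.

Suppose that a pure phase on the next ray breaks $F^-$. By duality, the present ray has string order. This forces it to preserve $F^+$. It also forces it to break $F^-$. Indeed, $F^+F^-$ rotates each spin by an angle proportional to its field, so by non-resonance a state with both symmetries is completely dephased, and a dephased state has no string order. Hence the breaking of $F^-$ propagates from ray to ray, always with $F^+$ unbroken. Along such a sequence of rays the purity of long blocks is strictly monotone, which is incompatible with stationarity. So neither symmetry is broken, every ray is dephased, and dephasing on two adjacent rays leaves only the trace.

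The incompatibility of order and disorder parameters goes back to \cite{KC}; see \cite{PWSVC,Le} for quantum chains. The use of anticommuting translates to restrict invariant states appears in \cite{NT}. The new point is to apply these ideas along light rays, where they combine with dephasing to give a monotonicity.

\subsection{Outline}

Section~\ref{s:prelim} sets up the infinite chain and recalls the ergodic decomposition. Section~\ref{s:rays} introduces the light-ray algebras. Section~\ref{s:main} proves the main results, assuming Lemma~\ref{l:ray}, which is proved in Section~\ref{s:proof}. Appendix~\ref{a:examples} verifies the examples.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}

Let $\cA$ be the quasi-local $C^*$-algebra of qubits indexed by $\Z$. We write $\tr$ for its tracial state and $\tau$ for the shift, so $\tau(Z_x)=Z_{x+1}$. For a unitary $W$, put $\Ad W(A)=WAW^*$. Set $\T=\mathbb R/2\pi\Z$. For $h\in\T^\Z$, let $\alpha_h$ be the automorphism of $\cA$ that acts on local operators by $A\mapsto U_h^*AU_h$. It enlarges supports by at most one site on each side.

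We call $h\in\T^\Z$ \emph{generic} if $\exp(4\ii\sum_xm_xh_x)\ne1$ for every nonzero, finitely supported $m\in\{-1,0,1\}^\Z$.

\subsection{The light cone}

Define the self-adjoint unitaries $z(x,t)=\alpha_h^t(Z_x)$ for $x,t\in\Z$.

\begin{lemma}\label{l:cone}
We have
\begin{equation}\label{e:eom0}
z(x,t+1)=z(x,t-1)\,z(x-1,t)\,z(x+1,t)\,e^{-2\ii h_xz(x,t)}.
\end{equation}
The operators $z(x,t)$ and $z(y,s)$ commute if $|x-y|\ge|t-s|$, and anticommute if $|x-y|=|t-s|-1$.
\end{lemma}

\begin{proof}
If $P$ and $Q$ anticommute, then $e^{\ii\vartheta P}Qe^{-\ii\vartheta P}=Qe^{-2\ii\vartheta P}$. Applying this to the factors in \eqref{e:U} gives
\begin{equation}\label{e:onestep}
z(x,-1)=-Y_x,\qquad z(x,1)=-Y_xZ_{x-1}Z_{x+1}e^{-2\ii h_xZ_x}.
\end{equation}
This is \eqref{e:eom0} for $t=0$. Applying $\alpha_h^t$ gives the general case.

By \eqref{e:onestep} and induction using \eqref{e:eom0}, for $t\ge1$ we have $z(x,t)=Z_{x-t}BZ_{x+t}$, where $B$ is supported strictly between $x-t$ and $x+t$. So for all $t\ge0$, the operator $z(x,t)$ commutes with $z(y,0)=Z_y$ when $|x-y|\ge t$. It anticommutes with $z(y,-1)=-Y_y$ when $|x-y|=t$. Now apply powers of $\alpha_h$.
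\end{proof}

\subsection{Random states}

Let $\Omega$ be the compact metrizable space of pairs $\xi=(h,\omega)$, where $h\in\T^\Z$ and $\omega$ is a state on $\cA$, with the weak-$*$ topology. The group $\Z^2$ acts on $\Omega$ by the homeomorphisms
\[
S_{y,s}(h,\omega)=\big(h_{\,\cdot+y},\ \omega\circ\alpha_h^s\circ\tau^y\big).
\]
A Borel probability measure $\PP$ on $\Omega$ is \emph{admissible} if it is invariant under this action and $h$ is $\PP$-almost surely generic. Admissibility is preserved by the spatial reflection $x\mapsto-x$.

Let $\fA=C(\Omega,\cA)$. It contains $C(\Omega)$ in its center. Each $z(x,t)$ is an element of $\fA$, and by \eqref{e:onestep} these elements and $C(\Omega)$ generate $\fA$. For $A\in\fA$ we write $\tr A\in C(\Omega)$ for the pointwise trace. The formula $(\gamma_{y,s}A)(\xi)=\alpha_h^s\tau^y\big(A(S_{y,s}\xi)\big)$ defines an action of $\Z^2$ on $\fA$, which commutes with $\tr$ and satisfies $\gamma_{y,s}z(x,t)=z(x+y,t+s)$.

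An admissible $\PP$ defines a $\gamma$-invariant state on $\fA$ by
\[
\bo(A)=\int\omega\big(A(\xi)\big)\,\mathrm d\PP(\xi).
\]
We say that $\bo$ is \emph{tracial on} a subalgebra $\fB\supset C(\Omega)$ if $\bo(A)=\bo(\tr A)$ for all $A\in\fB$. If $\bo$ is tracial on $\fA$, then $\omega=\tr$ almost surely. To see this, test against $fA$ with $f\in C(\Omega)$ and $A$ in a countable dense subset of $\cA$.

\subsection{Ergodic decomposition}

We use the following standard result; see \cite[Sections 4.1 and 4.3]{BR} or \cite[Chapter 6]{Ru}. We write $|A|^2=A^*A$.

\begin{theorem}\label{t:erg}
Let $\theta$ be an automorphism of a separable unital $C^*$-algebra $\fB$ such that $\|[A,\theta^kB]\|\to0$ as $|k|\to\infty$ for all $A,B\in\fB$. Call the extreme points of the set of $\theta$-invariant states \emph{ergodic}.
\begin{enumerate}
\item An invariant state $\nu$ is ergodic if and only if, for all $A\in\fB$,
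\begin{equation}\label{e:erg}
\lim_{n\to\infty}\nu\Big(\Big|\frac1n\sum_{k=0}^{n-1}\theta^kA-\nu(A)\Big|^2\Big)=0.
\end{equation}
\item Every invariant state is the barycenter of a unique Borel probability measure carried by the ergodic states.
\end{enumerate}
\end{theorem}

By \eqref{e:erg}, the restriction of an ergodic state to a $\theta$-invariant unital $C^*$-subalgebra is ergodic.

\section{Light-ray observables}\label{s:rays}

\subsection{Definitions}

We use the coordinates $u=x-t$ and $v=x+t$, and write $z_{u,v}=z(x,t)$ for $u\equiv v$ modulo $2$. The light rays with $u$ constant are called \emph{rows}, and those with $v$ constant are called \emph{columns}. The spatial reflection acts by $(u,v)\mapsto(-v,-u)$ and exchanges rows with columns. Put
\[
\theta=\gamma_{1,1},\qquad\kappa=\gamma_{1,0},\qquad\text{so that}\qquad \theta z_{u,v}=z_{u,v+2},\qquad \kappa z_{u,v}=z_{u+1,v+1}.
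\]
The commutation relations of Lemma~\ref{l:cone} become
\begin{equation}\label{e:comm}
\begin{aligned}
z_{u,v}z_{u',v'}&=z_{u',v'}z_{u,v}&&\text{if }(u-u')(v-v')\ge0,\\
z_{u,v}z_{u',v'}&=-z_{u',v'}z_{u,v}&&\text{if }(u-u')(v-v')<0\text{ and }\min(|u-u'|,|v-v'|)=1.
\end{aligned}
\end{equation}

The \emph{bonds} of row $u$ are the commuting self-adjoint unitaries
\[
e_{u,v}=z_{u,v-1}z_{u,v+1},\qquad u\not\equiv v.
\]
Multiplying \eqref{e:eom0} by $z(x-1,t)$, which commutes with every factor there, gives
\begin{equation}\label{e:eom}
e_{u-1,v}=e_{u+1,v}\,e^{-2\ii h_xz_{u,v}},\qquad x=\frac{u+v}2 .
\end{equation}
By \eqref{e:comm}, $e_{u\pm1,v}$ anticommutes with $z_{u,v}$ and commutes with every other $z_{u,v'}$. For either choice of sign, the pairs $(z_{u,v},e_{u\pm1,v})$, indexed by $v\equiv u$, therefore satisfy the relations of a chain of independent qubits.

\begin{definition}[Ray algebras]
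Let $\fN_u\subset\fA$ be the $C^*$-algebra generated by $C(\Omega)$, the operators $z_{u,v}$ of row $u$, and the bonds of row $u+1$. Let $\fE_u$ be the $C^*$-algebra generated by $C(\Omega)$ and the bonds of rows $u$ and $u+1$. An element is \emph{local} if it is a polynomial in these generators with coefficients in $C(\Omega)$.
\end{definition}

By \eqref{e:eom}, the bonds of row $u-1$ may be used in place of those of row $u+1$ in the definition of $\fN_u$. The automorphism $\theta$ shifts the qubit chain, so Theorem~\ref{t:erg} applies to $\fN_u$ and $\fE_u$. The automorphism $\kappa$ maps $\fN_u$ onto $\fN_{u+1}$ and $\fE_u$ onto $\fE_{u+1}$.

\begin{definition}[Spin flips]
The involutive automorphisms $F^+$ and $F^-$ of $\fN_u$ are
\[
F^\pm(A)=\lim_{n\to\infty}\Ad\Big(\prod_{|v|\le n}e_{u\pm1,v}\Big)(A).
\]
\end{definition}

The sequence is eventually constant when $A$ is local. The flip $F^\pm$ changes the sign of each $z_{u,v}$, and it fixes $C(\Omega)$ and the bonds of row $u\pm1$. The flips commute with $\theta$ and are intertwined by $\kappa$. We call $A$ \emph{even} or \emph{odd} for $F^\pm$ if $F^\pm A=A$ or $F^\pm A=-A$. Since a product of an even number of the $z_{u,v}$ is a product of bonds, we obtain the duality
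\begin{equation}\label{e:duality}
\{A\in\fN_u:F^+A=A\}=\fE_u=\{A\in\fN_{u+1}:F^-A=A\}.
\end{equation}

\subsection{Dephasing}

The following lemma is the only place where we use that $h$ is generic.

\begin{lemma}\label{l:dephase}
Let $\nu$ be a state on $\fN_u$ whose restriction to $C(\Omega)$ is a measure under which $h$ is almost surely generic. If $\nu$ is invariant under both $F^+$ and $F^-$, then it is invariant under $\Ad z_{u,v}$ for every $v\equiv u$.
\end{lemma}

\begin{proof}
The automorphism $F^+F^-$ fixes each $z_{u,v}$. By \eqref{e:eom}, it sends $e_{u-1,v}$ to $e_{u-1,v}e^{4\ii h_xz_{u,v}}$. It therefore multiplies $\sigma_v^\pm=e_{u-1,v}(1\pm z_{u,v})/2$ by $e^{\pm4\ii h_x}$.

The local elements are spanned over $C(\Omega)$ by finite products $M=\prod_vM_v$ with $M_v\in\{1,z_{u,v},\sigma_v^+,\sigma_v^-\}$. Suppose that some factor of $M$ is $\sigma_v^+$ or $\sigma_v^-$. Then $F^+F^-M=\chi M$, where $\chi=\exp(4\ii\sum_xm_xh_x)$ for a nonzero, finitely supported $m\in\{-1,0,1\}^\Z$. Hence $\nu(g(\chi-1)M)=0$ for all $g\in C(\Omega)$. Take $g=f\,(\bar\chi-1)/(|\chi-1|^2+\eta)$ with $f\in C(\Omega)$ and $\eta>0$. This gives
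\[
\nu(fM)=\nu\Big(\frac{\eta}{|\chi-1|^2+\eta}\,fM\Big).
\]
Since $\chi\ne1$ almost surely, the right side tends to zero as $\eta\downarrow0$, by Cauchy--Schwarz and dominated convergence.

So $\nu(fM)=0$ for every such $M$, and $\Ad z_{u,v}$ only changes its sign. All other products $M$ commute with $z_{u,v}$.
\end{proof}

\section{Rigidity and proof of the main theorems}\label{s:main}

In Sections~\ref{ss:lemmas} and \ref{ss:rigid} we fix an admissible measure $\PP$, with associated state $\bo$.

\subsection{Preliminary Lemmas}\label{ss:lemmas}

The next lemma is proved in Section~\ref{s:proof}.

\begin{lemma}\label{l:ray}
The state $\bo$ is tracial on $\fN_u$ for every $u$.
\end{lemma}

Let $\fN_v'$ be the algebra attached in the same way to column $v$. It is generated by $C(\Omega)$, the $z_{u,v}$ in that column, and the products of pairs in an adjacent column. Lemma~\ref{l:ray}, applied to the reflection of $\PP$, shows that $\bo$ is tracial on each $\fN'_v$.

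Consider a rectangle $u_1\le u\le u_2$, $v_1\le v\le v_2$. We call the operators $z_{u,v}$ in it \emph{letters}, and their products \emph{words}. Let $\fD[u_1,u_2;v_1,v_2]$ be the span of the words over $C(\Omega)$. The union of these algebras is dense in $\fA$.

\begin{lemma}\label{l:words}
Let $M$ be a word in this rectangle.
\begin{enumerate}
\item Suppose that $M$ has an even number of letters from row $u_2$. Then $M\in\fD[u_1,u_2-1;v_1,v_2]$ if $u_2-u_1\ge2$, and $M\in\fN_{u_1}$ if $u_2-u_1=1$.
\item Suppose that $M$ has an even number of letters from column $v_1$. Then $M\in\fD[u_1,u_2;v_1+1,v_2]$ if $v_2-v_1\ge2$, and $M\in\fN'_{v_2}$ if $v_2-v_1=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second claim is the reflection of the first. For the first, we may assume that the rectangle has a letter in row $u_2$. Let $w$ be the one with the largest value of $v$, which is $v_2$ or $v_2-1$. By \eqref{e:comm}, $w$ commutes or anticommutes with every letter. Each letter of row $u_2$ equals $w$ times a product of bonds $e_{u_2,v}$ with $v_1<v<v_2$.

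Substitute these expressions in $M$ and move all the factors $w$ to the front, where they cancel. Up to sign, what remains is a product of such bonds and of letters from the other rows. If $u_2-u_1=1$, it lies in $\fN_{u_1}$. If $u_2-u_1\ge2$, then \eqref{e:eom} expresses each $e_{u_2,v}$ through letters of rows $u_2-1$ and $u_2-2$.
\end{proof}

\subsection{Classification of invariant random states}\label{ss:rigid}

\begin{theorem}[Rigidity]\label{t:rigid}
Under every admissible measure, $\omega=\tr$ almost surely.
\end{theorem}

\begin{proof}
We show that $\bo$ is tracial on every $\fD[u_1,u_2;v_1,v_2]$. We induct on $u_2-u_1$ and, for fixed $u_2-u_1$, on $v_2-v_1$. If either difference is zero, the algebra lies in $\fN_{u_1}$ or $\fN'_{v_1}$, and the claim follows from Lemma~\ref{l:ray}.

Suppose that both differences are positive. It suffices to consider $A=fM$, where $f\in C(\Omega)$ and $M$ is a word. If $M$ has an even number of letters from row $u_2$ or from column $v_1$, then $\bo(A)=\bo(\tr A)$ by Lemma~\ref{l:words}, Lemma~\ref{l:ray} and the induction hypothesis. So assume that both numbers are odd, and put $A_j=\theta^jA$.

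Choose $u_0<u_1$ with $u_0\equiv v_1+1$, and let $w_j=z_{u_0,v_1+2j+1}$. By \eqref{e:comm}, among the operators $z_{u,v}$ with $u\ge u_1$, the unitary $w_j$ anticommutes with those in column $v_1+2j$ and commutes with those in all later columns. So $w_j$ anticommutes with $A_j$ and commutes with $A_k$ for $k>j$. The trace is invariant under $\Ad w_j$, and therefore
\[
\tr A=0,\qquad\tr(A_j^*A_k)=0\quad\text{for }j\neq k.
\]

Each $A_j^*A_k$ is a function times a word in the rows $u_1,\dots,u_2$, with an even number of letters from row $u_2$. By Lemma~\ref{l:words}, Lemma~\ref{l:ray} and the outer induction hypothesis, $\bo(A_j^*A_k)=\bo(\tr A_j^*A_k)$. Invariance under $\theta$ and Cauchy--Schwarz now give
\[
|\bo(A)|^2\le\bo\Big(\Big|\frac1n\sum_{j=0}^{n-1}A_j\Big|^2\Big)\le\frac{\|f\|_\infty^2}{n}.
\]
Letting $n\to\infty$, we find $\bo(A)=0=\bo(\tr A)$. This closes the induction. By density, $\bo$ is tracial on $\fA$.
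\end{proof}

\subsection{Passage to finite chains}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
Suppose that the theorem fails for some $\ell$ and $\varepsilon$. Then there is a sequence of counterexamples $(U,\rho)$ to \eqref{e:dyn} along which $L\to\infty$, $T\to\infty$ and $\delta\to0$. All limits below are taken along this sequence.

Extend $h^{(L)}$ periodically to $\Z$. For $x\in\Z/L\Z$ and $t\ge0$, define a state $\omega_{x,t}$ on $\cA$ as follows. On the sites $|y|\le L/4$ it agrees with $U^t\rho U^{-t}$, the site $y$ being identified with the site $x+y$ of the ring. On the other sites we take the product with the trace. Put
\[
\xi_{x,t}=\big(h^{(L)}_{x+\cdot},\,\omega_{x,t}\big),\qquad\PP_{L,T}=\frac1{LT}\sum_x\sum_{t=0}^{T-1}\delta_{\xi_{x,t}}.
\]
After passing to a subsequence, $\PP_{L,T}$ converges weakly to a probability measure $\PP$ on $\Omega$.

We check that $\PP$ is admissible. Let $A$ be supported on a fixed interval of $r$ sites. If $V$ is $\delta$-small, then
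\[
\|e^{\ii V}Ae^{-\ii V}-A\|\le\|[V,A]\|\le2(r+1)\delta\|A\|.
\]
The same bound, with $r+2$ in place of $r$, applies to $V'$ and $U_h^*AU_h$. Hence, for large $L$ and uniformly in $x$ and $t$,
\[
\omega_{x+1,t}(A)=\omega_{x,t}(\tau A),\qquad\omega_{x,t+1}(A)=\omega_{x,t}\big(\alpha_{h^{(L)}_{x+\cdot}}A\big)+O(r\delta\|A\|).
\]
The continuous functions of finitely many fields and finitely many local expectations are dense in $C(\Omega)$. So for every $G\in C(\Omega)$, both
\[
G(S_{1,0}\xi_{x,t})-G(\xi_{x+1,t})\qquad\text{and}\qquad G(S_{0,1}\xi_{x,t})-G(\xi_{x,t+1})
\]
tend to zero uniformly. Averaging over $x$ and $t$, with a boundary error of at most $2\|G\|_\infty/T$, shows that $\PP$ is invariant.

Next, the set $\{\operatorname{dist}(\sum_jm_jh_j,\frac\pi2\Z)<\eta\}$ is open in $\Omega$. Its $\PP$-measure is therefore at most the upper limit in \eqref{e:nr}. Letting $\eta\downarrow0$ and taking a countable union over $m$ and its translates, we see that $h$ is almost surely generic.

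By Theorem~\ref{t:rigid}, $\omega=\tr$ almost surely under $\PP$. Let $G(\xi)$ be the trace-norm distance from $2^{-\ell}I$ to the density matrix of $\omega$ on the sites $1,\dots,\ell$. This function is continuous, so $\int G\,\mathrm d\PP_{L,T}\to0$. But for large $L$ this integral is the left side of \eqref{e:dyn}, which exceeds $\varepsilon$. This is a contradiction.

The last claim of the theorem follows by taking $\rho=\psi\psi^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eth}]
Apply Theorem~\ref{t:dyn} with $V=V'=0$ and arbitrary $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:macro}]
We may assume that $\tr A=0$ and that $A$ is supported on $r$ consecutive sites. Fix $k$ and set $B_x=k^{-1}\sum_{j=1}^kA_{x+j}$. Then $\bar A=L^{-1}\sum_xB_x$ and $\tr(B_x^*B_x)\le2r\|A\|^2/k$. By convexity,
\[
\|\bar A\psi\|^2\le\frac1L\sum_x\langle\psi,B_x^*B_x\psi\rangle\le\|A\|^2\Big(\frac{2r}k+d_{k+r}(\psi)\Big).
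\]
Let $L\to\infty$ using Theorem~\ref{t:eth}, and then let $k\to\infty$.
\end{proof}

\section{Proof of Lemma~\ref{l:ray}}\label{s:proof}

In this section, invariance and ergodicity of a state refer to $\theta$ unless another automorphism is named.

\subsection{Order and string order}

Let $\mu$ be an invariant state on $\fE_u$, and let $B\in\fN_{u+1}$ be $F^-$-odd. By \eqref{e:duality}, each product $\theta^j(B^*)\theta^k(B)$ belongs to $\fE_u$. The sequence $k\mapsto\mu(B^*\theta^kB)$ is positive definite, so it is the Fourier transform of a finite measure on the unit circle. Let $\Lambda_\mu(B)$ be the mass of this measure at $1$. By dominated convergence,
\begin{equation}\label{e:Lambda}
\Lambda_\mu(B)=\lim_{n\to\infty}\frac1{n^2}\sum_{j\in J_n}\sum_{k\in K_n}\mu\big(\theta^j(B^*)\,\theta^k(B)\big)
\end{equation}
for any intervals $J_n,K_n$ of $n$ integers each.

\begin{definition}
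The state $\mu$ is \emph{ordered} if $\Lambda_\mu(B)>0$ for some $F^-$-odd $B\in\fN_{u+1}$.
\end{definition}

The quantity $\Lambda_\mu(B)$ is continuous in $B$ and Borel in $\mu$. So we may take $B$ to be local, and by separability the ordered states form a Borel set.

\begin{lemma}\label{l:order}
Let $\nu$ be an ergodic state on $\fN_0$ under which $h$ is almost surely generic.
\begin{enumerate}
\item The restriction $\nu|_{\fE_{-1}}$ is ordered if and only if $\nu$ is not $F^-$-invariant.
\item If $\nu|_{\fE_0}$ is ordered, then $\nu$ is $F^+$-invariant and is not $F^-$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\in\fN_0$ be $F^-$-odd. By \eqref{e:erg} and \eqref{e:Lambda}, $\Lambda_{\nu|_{\fE_{-1}}}(B)=|\nu(B)|^2$. A state is $F^-$-invariant exactly when it vanishes on the odd elements, so the first claim follows.

For the second, choose a local $F^-$-odd $B\in\fN_1$ with $\Lambda:=\Lambda_{\nu|_{\fE_0}}(B)>0$. Write $B=z_{1,1}B_0$, where $B_0$ is a local element of $\fE_0\subset\fN_0$. For $j<k$,
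\begin{equation}\label{e:string}
\theta^j(B^*)\,\theta^k(B)=\theta^j(B_0^*)\Big(\prod_{j<i\le k}e_{1,2i}\Big)\theta^k(B_0).
\end{equation}
Consider an element of $\fN_0$ supported between the two ends of this string and far from both. It commutes with the outer factors in \eqref{e:string}, and conjugation by the middle factor acts on it as $F^+$. If it is $F^+$-odd, it therefore anticommutes with \eqref{e:string}. Define
\[
D_n=\frac1{n^2}\sum_{j=-3n}^{-2n-1}\ \sum_{k=2n}^{3n-1}\theta^j(B^*)\,\theta^k(B).
\]
Then $\|D_n\|\le\|B\|^2$, and $\nu(D_n)\to\Lambda$ by \eqref{e:Lambda}.

Let $A\in\fN_0$ be local and $F^+$-odd, and put $C_n=n^{-1}\sum_{i=0}^{n-1}\theta^iA$. For large $n$, the operators $C_n$ and $D_n$ anticommute. Using \eqref{e:erg} for $A$ and $A^*$, together with Cauchy--Schwarz, we get
\[
0=\nu(C_nD_n+D_nC_n)=2\nu(A)\nu(D_n)+o(1).
\]
Thus $\nu(A)\Lambda=0$, so $\nu(A)=0$. This proves that $\nu$ is $F^+$-invariant.

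If $\nu$ were also $F^-$-invariant, then by Lemma~\ref{l:dephase} it would be invariant under $\Ad z_{0,0}$. But $z_{0,0}$ is $F^+$-odd, so $z_{0,0}D_nz_{0,0}=-D_n$ for large $n$. This would give $\nu(D_n)=0$, contradicting $\Lambda>0$.
\end{proof}

\subsection{Purity}

For an invariant state $\nu$ on $\fN_0$, define two invariant states on the \emph{same} algebra $\fE_{-1}$ by
\[
\nu_-=\nu|_{\fE_{-1}},\qquad\nu_+=(\nu\circ\kappa)|_{\fE_{-1}}.
\]
Thus $\nu_-$ records the $F^-$-even part of $\nu$, and $\nu_+$ records a translate of its $F^+$-even part.

\begin{lemma}\label{l:purity}
For each $n\ge1$ there is a bounded Borel function $\Pi_n$ on the invariant states of $\fE_{-1}$ such that the following holds for every invariant state $\nu$ on $\fN_0$. If $\nu$ is $F^+$-invariant, then $\Pi_n(\nu_+)\ge\Pi_n(\nu_-)$ for all $n$, and equality holds for all $n$ only if $\nu$ is also $F^-$-invariant. The same is true with the signs exchanged.
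\end{lemma}

\begin{proof}
For a state $\nu$ and a linear subspace $\fW$ of its domain, put
\[
\Pi(\nu,\fW)=\sup_{A\in\fW}\big(2\operatorname{Re}\nu(A)-\nu(\tr A^*A)\big).
\]
This is the squared norm of $\nu|_\fW$ for the semi-inner product $\nu(\tr A^*B)$. It is nonnegative, it vanishes exactly when $\nu|_\fW=0$, and it is additive over orthogonal sums. As a supremum of continuous functions, it is Borel in $\nu$. If $\fW$ is spanned over $C(\Omega)$ by $K$ unitaries that are orthonormal for $\tr$, then $\Pi(\nu,\fW)\le K$ by Cauchy--Schwarz. This applies to distinct monomials in the generators of a qubit chain.

Let $I=[p,q]$ be an interval of integers with $p<q$. Let $\fE_u(I)$ be generated by $C(\Omega)$ and the bonds $e_{u,v}$, $e_{u+1,v}$ with $v\in I$. Let $\fN_0(I)$ be generated by $C(\Omega)$, the $z_{0,v}$ with $p-1\le v\le q+1$, and the $e_{1,v}$ with $v\in I$. By \eqref{e:eom}, we may use $e_{-1,v}$ in place of $e_{1,v}$. Hence both flips preserve $\fN_0(I)$. Its $F^+$-even part is $\fE_0(I)$, and its $F^-$-even part is $\fE_{-1}(I)$.

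For either flip, the even and odd parts are orthogonal, because the flip is inner on local elements and so preserves $\tr$. Writing $\fW^\pm(I)$ for the $F^\pm$-odd part of $\fN_0(I)$, we obtain
\begin{equation}\label{e:pyth}
\Pi\big(\nu,\fE_0(I)\big)+\Pi\big(\nu,\fW^+(I)\big)=\Pi\big(\nu,\fN_0(I)\big)=\Pi\big(\nu,\fE_{-1}(I)\big)+\Pi\big(\nu,\fW^-(I)\big).
\end{equation}

Set $I_n=[-n,n]$, and define
\[
\Pi_n(\mu)=\Pi\big(\mu,\fE_{-1}(I_n)\big)+\Pi\big(\mu,\fE_{-1}(I_n+1)\big).
\]
We have $\kappa\fE_{-1}(I)=\fE_0(I+1)$ and $\theta\fE_0(I)=\fE_0(I+2)$. Since $\nu$ is $\theta$-invariant and both automorphisms commute with $\tr$, it follows that
\[
\Pi_n(\nu_+)=\Pi\big(\nu,\fE_0(I_n)\big)+\Pi\big(\nu,\fE_0(I_n+1)\big).
\]
Summing \eqref{e:pyth} over the two intervals gives
\[
\Pi_n(\nu_+)-\Pi_n(\nu_-)=\sum_{I\in\{I_n,\,I_n+1\}}\Big(\Pi\big(\nu,\fW^-(I)\big)-\Pi\big(\nu,\fW^+(I)\big)\Big).
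\]
The terms involving $\fW^\pm$ vanish for all $n$ exactly when $\nu$ is $F^\pm$-invariant. The lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Lemma~\ref{l:ray}]
Let $\nu$ be a random ergodic state on $\fN_0$, distributed according to the ergodic decomposition of $\bo|_{\fN_0}$. The restrictions of $\nu$ to $C(\Omega)$ average to $\PP$. So, for almost every $\nu$, the field $h$ is almost surely generic under $\nu$, and Lemmas~\ref{l:dephase} and \ref{l:order} apply.

The states $\nu_-$ and $\nu_+$ are ergodic. Since $\bo\circ\kappa=\bo$, both have barycenter $\bo|_{\fE_{-1}}$. By the uniqueness in Theorem~\ref{t:erg},
\begin{equation}\label{e:samelaw}
\nu_-\text{ and }\nu_+\text{ have the same law.}
\end{equation}

Let $O_\pm$ be the event that $\nu_\pm$ is ordered. Note that $\nu_+$ is ordered exactly when $\nu|_{\fE_0}$ is. By Lemma~\ref{l:order}, $O_-$ is the event that $\nu$ is not $F^-$-invariant. The same lemma shows that $O_+\subset O_-$ and that $\nu$ is $F^+$-invariant on $O_+$. The two events have equal probability by \eqref{e:samelaw}, so they coincide up to a null set. Using \eqref{e:samelaw} again,
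\[
\E\big[\mathbf 1_{O_+}\big(\Pi_n(\nu_+)-\Pi_n(\nu_-)\big)\big]=\E\big[\mathbf 1_{O_+}\Pi_n(\nu_+)\big]-\E\big[\mathbf 1_{O_-}\Pi_n(\nu_-)\big]=0.
\]
By Lemma~\ref{l:purity}, the integrand on the left is nonnegative. It therefore vanishes almost surely for every $n$, and so $\nu$ is $F^-$-invariant almost everywhere on $O_+$. Since $O_+\subset O_-$, this is possible only if $O_+$ is null. Then $O_-$ is null too, and $\nu$ is almost surely $F^-$-invariant.

Now Lemma~\ref{l:purity} gives $\Pi_n(\nu_-)\ge\Pi_n(\nu_+)$ almost surely. The two sides have equal expectations by \eqref{e:samelaw}, so $\nu$ is almost surely $F^+$-invariant as well. We average over $\nu$, translate by $\kappa$, and apply Lemma~\ref{l:dephase}. This shows that, for every $u$, the state $\bo|_{\fN_u}$ is invariant under $F^+$, under $F^-$, and under each $\Ad z_{u,v}$.

It remains to identify the state. Both $\bo$ and $\tr$ vanish on the $F^+$-odd elements of $\fN_u$. By \eqref{e:duality}, it suffices to consider $A=fM$, where $f\in C(\Omega)$ and $M$ is a nonempty product of distinct bonds from rows $u$ and $u+1$. If $M$ contains $e_{u+1,v}$, it anticommutes with $z_{u,v}$, and invariance on $\fN_u$ gives $\bo(A)=0$. If $M$ contains $e_{u,v}$, it anticommutes with $z_{u+1,v}$, and invariance on $\fN_{u+1}$ gives $\bo(A)=0$. In both cases $\tr A=0$ for the same reason. Hence $\bo$ is tracial on $\fN_u$.
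\end{proof}

\appendix
\section{Examples}\label{a:examples}

\paragraph{Non-resonant fields.}
In both examples of Remark~\ref{r:examples}, the $O(k)$ windows that wrap around the ring do not affect \eqref{e:nr}. It suffices to show that the empirical distribution of $\sum_jm_jh_{x+j}$ converges to a law without atoms.

For i.i.d.\ fields, this holds almost surely by Birkhoff's ergodic theorem. The limit is the law of $\sum_jm_jh_j$, which has no atoms because it is a convolution with an atomless factor.

For quasi-periodic fields,
\[
\sum_jm_jh_{x+j}=\lambda\operatorname{Re}\big(c\,e^{\ii(2\pi\beta x+\vartheta)}\big),\qquad c=\sum_jm_je^{2\pi\ii\beta j}.
\]
The number $e^{2\pi\ii\beta}=(-1)^{2\beta}$ is transcendental by the Gelfond--Schneider theorem, so $c\ne0$. By equidistribution of $\beta x$ modulo $1$, the limit is an arcsine law, which has no atoms.

\paragraph{Zero field.}
Let $h\equiv0$. By \eqref{e:onestep}, $U_h^*Y_xZ_{x+1}U_h=Y_{x+1}Z_{x+2}$. So $Q=L^{-1}\sum_xY_xZ_{x+1}$ commutes with $U_h$. The product state with $Y=1$ on odd sites and $Z=1$ on even sites shows that $\|Q\|\ge1/2-o(1)$. Some joint eigenvector $\psi$ of $Q$ and $U_h$ therefore has $d_2(\psi)\ge1/2-o(1)$.

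\paragraph{An eigenstate with a local defect.}
This is a rainbow state in the sense of \cite{LYWGIX}. Let $L=2n$ and $\bar x=1-x$. Take $h_1,\dots,h_n$ i.i.d.\ without atoms, and set $h_{\bar x}=-(-1)^xh_x$ for $1\le x\le n$. These fields are almost surely non-resonant, by the argument above.

Let $\psi$ be the product over $1\le x\le n$ of the Bell states on $\{x,\bar x\}$ with $X_xX_{\bar x}=-1$ and $Z_xZ_{\bar x}=(-1)^x$. Then $\psi$ is annihilated by $X_x+X_{\bar x}$ and by $h_xZ_x+h_{\bar x}Z_{\bar x}$ for $1\le x\le n$. It is annihilated by $Z_xZ_{x+1}+Z_{\bar x}Z_{\bar x-1}$ for $1\le x<n$. The two remaining terms $Z_0Z_1$ and $Z_nZ_{n+1}$ act on it as scalars. So $\psi$ is an eigenvector of $U_h$, and its restriction to the sites $\{0,1\}$ is pure.

\begin{thebibliography}{99}\small

\bibitem{AWGG} M. Akila, D. Waltner, B. Gutkin and T. Guhr, \emph{Particle-time duality in the kicked Ising spin chain}, J. Phys. A \textbf{49} (2016).

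\bibitem{BBS} Z. Bao, T. Bucht and K. Schnelli, \emph{Order statistics for edge eigenvectors of Wigner matrices}, arXiv:2606.17425.

\bibitem{BCLX} L. Benigni, N. Chen, P. Lopatto and X. Xie, \emph{Fluctuations in quantum unique ergodicity at the spectral edge}, arXiv:2303.11142.

\bibitem{BL} L. Benigni and P. Lopatto, \emph{Quantitative eigenvector universality for generalized Wigner matrices}, arXiv:2606.06419.

\bibitem{BKP1} B. Bertini, P. Kos and T. Prosen, \emph{Exact spectral form factor in a minimal model of many-body quantum chaos}, Phys. Rev. Lett. \textbf{121} (2018).

\bibitem{BKP2} B. Bertini, P. Kos and T. Prosen, \emph{Entanglement spreading in a minimal model of maximal many-body quantum chaos}, Phys. Rev. X \textbf{9} (2019).

\bibitem{BKP3} B. Bertini, P. Kos and T. Prosen, \emph{Exact correlation functions for dual-unitary lattice models in $1+1$ dimensions}, Phys. Rev. Lett. \textbf{123} (2019).

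\bibitem{BKL} G. Biroli, C. Kollath and A. L\"auchli, \emph{Effect of rare fluctuations on the thermalization of isolated quantum systems}, Phys. Rev. Lett. \textbf{105} (2010).

\bibitem{BY} P. Bourgade and H.-T. Yau, \emph{The eigenvector moment flow and local quantum unique ergodicity}, Comm. Math. Phys. \textbf{350} (2017).

\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}, 2nd ed., Springer, 1987.

\bibitem{CEH} G. Cipolloni, L. Erd\H{o}s and J. Henheik, \emph{On a Rosenzweig--Porter-type model}, arXiv:2607.02446.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, \emph{Eigenstate thermalization hypothesis for Wigner matrices}, Comm. Math. Phys. \textbf{388} (2021).

\bibitem{CES2} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, \emph{Normal fluctuation in quantum ergodicity for Wigner matrices}, Ann. Probab. \textbf{50} (2022).

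\bibitem{DKPR} L. D'Alessio, Y. Kafri, A. Polkovnikov and M. Rigol, \emph{From quantum chaos and eigenstate thermalization to statistical mechanics and thermodynamics}, Adv. Phys. \textbf{65} (2016).

\bibitem{DR} L. D'Alessio and M. Rigol, \emph{Long-time behavior of isolated periodically driven interacting lattice systems}, Phys. Rev. X \textbf{4} (2014).

\bibitem{De} J. M. Deutsch, \emph{Quantum statistical mechanics in a closed system}, Phys. Rev. A \textbf{43} (1991).

\bibitem{EHR} L. Erd\H{o}s, J. Henheik and V. Riabov, \emph{Anomalous rate of eigenstate thermalisation at singularities of the density of states}, arXiv:2607.03546.

\bibitem{FP} F. Fritzsch and T. Prosen, \emph{Eigenstate thermalization in dual-unitary quantum circuits: asymptotics of spectral functions}, Phys. Rev. E \textbf{103} (2021).

\bibitem{KC} L. P. Kadanoff and H. Ceva, \emph{Determination of an operator algebra for the two-dimensional Ising model}, Phys. Rev. B \textbf{3} (1971).

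\bibitem{KLW} J. P. Keating, N. Linden and H. J. Wells, \emph{Spectra and eigenstates of spin chain Hamiltonians}, Comm. Math. Phys. \textbf{338} (2015).

\bibitem{KIH} H. Kim, T. N. Ikeda and D. A. Huse, \emph{Testing whether all eigenstates obey the eigenstate thermalization hypothesis}, Phys. Rev. E \textbf{90} (2014).

\bibitem{LYWGIX} C. M. Langlett, Z.-C. Yang, J. Wildeboer, A. V. Gorshkov, T. Iadecola and S. Xu, \emph{Rainbow scars: from area to volume law}, Phys. Rev. B \textbf{105} (2022).

\bibitem{LDM} A. Lazarides, A. Das and R. Moessner, \emph{Equilibrium states of generic quantum systems subject to periodic driving}, Phys. Rev. E \textbf{90} (2014).

\bibitem{Le} M. Levin, \emph{Constraints on order and disorder parameters in quantum spin chains}, Comm. Math. Phys. \textbf{378} (2020).

\bibitem{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006).

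\bibitem{LDPG} L. Logari\'c, S. Dooley, S. Pappalardi and J. Goold, \emph{Quantum many-body scars in dual-unitary circuits}, Phys. Rev. Lett. \textbf{132} (2024).

\bibitem{Mo} T. Mori, \emph{Weak eigenstate thermalization with large deviation bound}, arXiv:1609.09776.

\bibitem{NT} H. Narnhofer and W. Thirring, \emph{$C^*$-dynamical systems that are asymptotically highly anticommutative}, Lett. Math. Phys. \textbf{35} (1995).

\bibitem{No} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

\bibitem{Os} M. Osman, \emph{Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices}, arXiv:2609.11630.

\bibitem{PWSVC} D. P\'erez-Garc\'ia, M. M. Wolf, M. Sanz, F. Verstraete and J. I. Cirac, \emph{String order and symmetries in quantum spin lattices}, Phys. Rev. Lett. \textbf{100} (2008).

\bibitem{PBCP} L. Piroli, B. Bertini, J. I. Cirac and T. Prosen, \emph{Exact dynamics in dual-unitary quantum circuits}, Phys. Rev. B \textbf{101} (2020).

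\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem{Ru} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{SM} N. Shiraishi and T. Mori, \emph{Systematic construction of counterexamples to the eigenstate thermalization hypothesis}, Phys. Rev. Lett. \textbf{119} (2017).

\bibitem{Sr} M. Srednicki, \emph{Chaos and quantum thermalization}, Phys. Rev. E \textbf{50} (1994).

\bibitem{SHRE} S. Sugimoto, J. Henheik, V. Riabov and L. Erd\H{o}s, \emph{Eigenstate thermalisation hypothesis for translation invariant spin systems}, J. Stat. Phys. \textbf{190} (2023).

\bibitem{TMASP} C. J. Turner, A. A. Michailidis, D. A. Abanin, M. Serbyn and Z. Papi\'c, \emph{Weak ergodicity breaking from quantum many-body scars}, Nature Phys. \textbf{14} (2018).

\end{thebibliography}

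\end{document}
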